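\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathcal{P}}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ddr}{\mathrm{d}}
\newcommand{\dr}{\partial}
\newcommand{\mubf}{\bm{\mu}}
\newcommand{\pibf}{\bm{\pi}}
\newcommand{\vbf}{\mathbf{v}}
\newcommand{\ebf}{\mathbf{e}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{crl}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\begin{document}

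\title[Harmonic mappings valued in Busemann spaces]{Harmonic mappings valued in Busemann spaces: the critical dimension is seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interior regularity of mappings which are defined on an open subset of $\R^p$, take their values in a metric space with nonpositive curvature in the sense of Busemann, and minimize the Dirichlet energy of Korevaar and Schoen. Under the stronger curvature condition of Alexandrov such mappings are known to be Lipschitz. We show that for Busemann targets regularity depends on $p$, and we find the exact threshold.

If $p \leqslant 6$, harmonic mappings are H\"older continuous, with estimates which do not depend on the target. The same holds for every separable Banach space. The proof uses as a competitor the barycenter of a measure-valued mapping, which solves the generalized continuity equation of Brenier and Lavenant.

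If $p \geqslant 7$, there exist a compact Busemann space and a discontinuous harmonic mapping valued in it. Minimality is proved with an explicit calibration.

We also show that for $p \geqslant 13$ the target of the counterexample can be a finite-dimensional strictly convex normed space, and that for $p \leqslant 5$ harmonic mappings valued in the quadratic Wasserstein space are H\"older continuous.
\end{abstract}

\keywords{Harmonic maps; Busemann spaces; Wasserstein space; regularity; calibrations}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Harmonic mappings and nonpositive curvature}

Let $\Omega$ be an open subset of $\R^p$ and $(Y,d)$ a metric space. A Sobolev mapping $u : \Omega \to Y$ has no gradient, but it has a speed $m_u(\xi,\theta)$ at almost every point $\xi$ in every direction $\theta$. The Dirichlet energy of Korevaar and Schoen \cite{KS} is
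\begin{equation*}
\Dir(u) = \int_\Omega \E_\theta \left[ m_u(\xi,\theta)^2 \right] \ddr \xi,
\end{equation*}
where $\E_\theta$ is the mean over unit vectors, and its local minimizers are called \emph{harmonic}. The central regularity theorem of the subject states that harmonic mappings are locally Lipschitz when $Y$ has nonpositive curvature in the sense of Alexandrov \cite{GS,KS}.

There is a weaker notion of nonpositive curvature, due to Busemann \cite{Busemann}: one only asks that the distance between two geodesics be a convex function. This is the notion suited to Finsler geometry. For instance every strictly convex normed space is a Busemann space, while it satisfies the condition of Alexandrov only if its norm comes from a scalar product. It is also a natural assumption for the Dirichlet problem, because it is what makes the energy convex along geodesic homotopies. We refer to the book of Jost \cite{Jost} for both notions.

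The proof of regularity, however, does not survive this weakening. It rests on comparison inequalities for quadrilaterals which imply that $d(u(\xi),u(\xi+h))^2$ is subharmonic, and these inequalities fail in normed spaces. One is left with the following question.
\begin{center}
\emph{Are harmonic mappings valued in a Busemann space continuous?}
\end{center}
To our knowledge it was open in every dimension $p \geqslant 3$, already for a general strictly convex norm on $\R^m$. The purpose of this article is to answer it in all dimensions.

\begin{theo*}
If $p \leqslant 6$, every harmonic mapping from an open subset of $\R^p$ to a complete separable Busemann space is locally H\"older continuous, with an exponent depending only on $p$. If $p \geqslant 7$, there is a harmonic mapping from $\R^p$ to a compact Busemann space which has no continuous representative.
\end{theo*}

\subsection{Related works}

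For Alexandrov targets the Lipschitz estimate has been extended to very general source spaces \cite{ZZ,Gigli,MS}. For more general targets, Guo and Wenger \cite{GW} solved the Dirichlet problem in every dimension in a class which contains dual Banach spaces. Lytchak and Wenger \cite{LW} proved H\"older regularity for $p=2$ when the target has a quadratic isoperimetric inequality, which covers the planar case of our theorem. For smooth Finsler manifolds, Tachikawa \cite{Tachikawa} obtained partial regularity in low dimensions. Convex functions are pulled back to subharmonic ones when they admit suitable gradient flows \cite{LMTV}, but we will see that this property fails in Busemann spaces.

Our method comes from the theory of harmonic mappings valued in the Wasserstein space, proposed by Brenier \cite{Brenier} and developed by Lavenant \cite{Lavenant}. There, the energy of a measure-valued mapping is computed with a continuity equation whose velocity field is matrix-valued. Lavenant showed that for $p \geqslant 2$ such a mapping need not be a superposition of ordinary mappings, and he proved a duality theorem for the Dirichlet problem. In \cite{Lavenant} the lack of a superposition principle is a difficulty. Here it is a resource, as it provides new competitors for a problem in which no measure appears.

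Several other ingredients are borrowed.
\begin{itemize}
\item[$\bullet$] Proving a decay of the energy by improving on the conical extension goes back to Reifenberg \cite{Reifenberg}. We use this idea in the form that it takes in Almgren's theory of $Q$-valued functions, see \cite{DLS}.
\item[$\bullet$] Contracting barycenters in Busemann spaces are due to Es-Sahib and Heinich \cite{EH} and to Navas \cite{Navas}. Composing a measure-valued mapping with a barycenter is a standard device in Lipschitz extension theory \cite{LN,MN}.
\item[$\bullet$] J\"ager and Kaul \cite{JK} showed that the equator map into the sphere $\Sph^p$ is minimizing exactly when $p \geqslant 7$, and Schoen and Uhlenbeck \cite{SU} proved regularity in a closed hemisphere for $p \leqslant 6$. Our threshold comes from the same Hardy inequality, although our targets have nonpositive curvature.
\item[$\bullet$] The mapping used in our finite-dimensional example is of the type introduced by Ne\v{c}as \cite{Necas} and by \v{S}ver\'ak and Yan \cite{SY} to produce singular minimizers of convex functionals. They design the integrand for the mapping, whereas we can only choose a norm on the target. In \cite{SY} there are unbounded minimizers for $p=5$, which our theorem forbids for the Dirichlet energy of any norm.
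\end{itemize}

\subsection{Main definitions and results}

We now describe the content of the article. The discussion is informal, and precise statements are given in the corresponding sections.

\bigskip

Section \ref{section_preliminaries} recalls the definition of the energy. It also introduces the only property of the target that the regularity proof uses: the existence of a barycenter map which is $1$-Lipschitz for the Wasserstein distance $W_1$.

\bigskip

Section \ref{section_regularity} is devoted to the positive result (Theorem \ref{theorem_regularity}). Let $g$ be the restriction of a harmonic mapping to the unit sphere $\Sph$ of $\R^p$. Comparison with the cone $g(\xi/|\xi|)$ shows that $r^{2-p}\Dir(u,B_r)$ is nondecreasing, which just fails to give continuity. To obtain H\"older regularity it is enough to beat the cone by a fixed factor.

Without knowing anything about $Y$, one may try $g \circ f$, where $f$ maps the ball to $\Sph$ and is the identity on the boundary. But $\xi/|\xi|$ already has the least Dirichlet energy among such $f$ \cite{BCL,Lin}. We let instead $f$ take its values in the probability measures on $\Sph$, and we apply the barycenter map at the end. More precisely, we replace the point $\xi/|\xi|$ by the uniform measure on a small sphere of radius $\eta(|\xi|)$ around it. Since $\Sph$ is positively curved, this measure is cheaper to move than its center. To second order the energy changes by a positive multiple of
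\begin{equation}
\label{equation_hardy_intro}
\int \left( |\nabla \eta|^2 - (p-1) \frac{\eta^2}{|\xi|^2} \right) \ddr \xi,
\end{equation}
which can be made negative if and only if $(p-2)^2/4 < p-1$, that is $p \leqslant 6$.

\bigskip

In Section \ref{section_counterexample} we show that this limitation is not an artifact of the proof (Theorem \ref{theorem_counterexample}). For $p=7$, the mapping $\xi \mapsto \delta_{\xi/|\xi|}$ minimizes the energy among all mappings valued in $(\Prob(\Sph),W_1)$. We prove it by duality. To each direction $\theta$ we attach a Kantorovich potential, namely the distance to a suitable point of $\Sph$, and we compute the divergence of the resulting field. The inequality that we get has a remainder, which leaves enough room to make the distance strictly convex.

\bigskip

Section \ref{section_examples} contains two examples. The first one is a strictly convex norm on $\R^{90}$ which admits discontinuous harmonic mappings for $p \geqslant 13$ (Theorem \ref{theorem_normed}). The second one is the quadratic Wasserstein space, where our method gives H\"older regularity for $p \leqslant 5$ (Corollary \ref{corollary_wasserstein}).

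\bigskip

Let us say what we do not prove. We make no attempt to find the best H\"older exponent, and we do not know if harmonic mappings are Lipschitz for $2 \leqslant p \leqslant 6$. The threshold is sharp for Busemann spaces, but if the target is required to be a whole Banach space our results leave the dimensions $7 \leqslant p \leqslant 12$ undecided. Finally, we only treat Euclidean sources and interior regularity. Sections \ref{section_regularity} and \ref{section_counterexample} can be read independently of each other.

\section{Preliminaries}
\label{section_preliminaries}

\subsection{Notations}

Throughout, $\Omega$ is an open subset of $\R^p$ and $B$ is the open unit ball. The unit sphere $\Sph = \Sph^{p-1}$ carries its geodesic distance $d_\Sph$ and its uniform probability measure $\sigma$. Its area is denoted by $|\Sph|$. Integration of a variable $\theta \in \Sph$ against $\sigma$ is denoted by $\E_\theta$. Given $\xi \neq 0$ and a direction $\theta$, we always write
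\begin{equation*}
\xi = r \omega, \quad r = |\xi|, \qquad \theta = s \omega + \tau, \quad \tau \perp \omega.
\end{equation*}
Thus $\E_\theta [s^2] = 1/p$ and $\E_\theta [|\tau|^2] = (p-1)/p$. The target $(Y,d)$ is a complete separable metric space, and $(y_j)_{j \geqslant 1}$ is a dense sequence in $Y$.

\subsection{Busemann spaces and barycenters}

A geodesic metric space is a \emph{Busemann space} if $t \mapsto d(\gamma(t),\tilde\gamma(t))$ is convex for any constant-speed geodesics $\gamma, \tilde\gamma : [0,1] \to Y$. A convex subset of a strictly convex normed space is a Busemann space, since its geodesics are the affine segments.

For $q \in \{1,2\}$ we call $\Prob_q(Y)$ the set of Borel probability measures on $Y$ with finite moment of order $q$. It is endowed with the Wasserstein distance $W_q$: the number $W_q(\mu,\nu)^q$ is the infimum of $\int d(y,y')^q$ over all couplings of $\mu$ and $\nu$. The image of $\mu$ by a map $g$ is written $g \# \mu$.

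\begin{defi}
The space $Y$ is $q$-barycentric if there exists $\beta : \Prob_q(Y) \to Y$ such that $\beta(\delta_y) = y$ for all $y \in Y$, and $d(\beta(\mu),\beta(\nu)) \leqslant W_q(\mu,\nu)$ for all $\mu, \nu \in \Prob_q(Y)$.
\end{defi}

\noindent Closed convex subsets of separable Banach spaces are $1$-barycentric, with $\beta$ the usual mean. We will use the following result.

\begin{theo}[\cite{EH,Navas}]
\label{theorem_barycenter}
Every complete separable Busemann space is $1$-barycentric.
\end{theo}

\noindent More generally, the conclusion holds as soon as $Y$ has a conical bicombing \cite{Basso}. This means that one can select geodesics $\gamma_{xy}$ such that $d(\gamma_{xy}(t),\gamma_{x'y'}(t)) \leqslant (1-t)d(x,x') + t\, d(y,y')$.

\subsection{The Dirichlet energy}

We follow the approach of Reshetnyak \cite{Reshetnyak1}.

\begin{defi}
A measurable mapping $u : \Omega \to Y$ belongs to $H^1(\Omega,Y)$ if all the functions $u_j := d(u,y_j)$ belong to $H^1(\Omega)$ and $\sup_j |\nabla u_j| \in L^2(\Omega)$. In this case we set
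\begin{equation*}
m_u(\xi,\theta) := \sup_j |\nabla u_j(\xi) \cdot \theta|, \qquad e_u(\xi) := \E_\theta \left[ m_u(\xi,\theta)^2 \right], \qquad \Dir(u,A) := \int_A e_u(\xi) \ddr \xi.
\end{equation*}
\end{defi}

\noindent The spaces $H^1_\loc(\Omega,Y)$ and $H^1(\Sph,Y)$ are defined in the same way. Notice that $m_u(\xi,\cdot)$ is a seminorm and that
\begin{equation}
\label{equation_scalar_gradient}
|\nabla u_j|^2 \leqslant p \, e_u \quad \text{for all } j.
\end{equation}
Up to a factor depending on $p$, $\Dir$ is the energy of Korevaar and Schoen, see \cite[Section 1]{KS} and \cite{Reshetnyak2}. If $Y$ is a Hilbert space or a finite-dimensional normed space, then $H^1$ is the usual Sobolev space and $m_u(\xi,\theta) = \| \dr_\theta u(\xi) \|$.

\begin{prop}
\label{proposition_sobolev}
Let $u \in H^1(\Omega,Y)$ and let $v : \Omega \to Y$ be measurable with $d(v,y_1) \in L^2(\Omega)$.
\begin{itemize}
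\item[(i)] If $f : Y \to \R$ is $1$-Lipschitz, then $f \circ u \in H^1_\loc(\Omega)$, and for a.e.\ $\xi$ one has $|\nabla (f \circ u)(\xi) \cdot \theta| \leqslant m_u(\xi,\theta)$ for all $\theta$.
\item[(ii)] Let $\theta \in \Sph$. On a.e.\ line parallel to $\theta$, the mapping $u$ agrees a.e.\ with a locally absolutely continuous curve whose metric derivative is $m_u(\cdot,\theta)$.
\item[(iii)] Let $M \geqslant 0$ be measurable on $\Omega \times \Sph$, with $M(\cdot,\theta) \in L^2(\Omega)$ for every $\theta$. Assume that $\Omega$ is bounded and that, for every $\theta \in \Sph$ and $h>0$,
\begin{equation*}
d(v(\xi+h\theta),v(\xi)) \leqslant \int_0^h M(\xi+t\theta,\theta) \ddr t
\end{equation*}
for a.e.\ $\xi$ such that $[\xi,\xi+h\theta] \subset \Omega$. Then $v \in H^1(\Omega,Y)$ and $m_v \leqslant M$ a.e.
\end{itemize}
\end{prop}

\begin{proof}
For (i), write $f \circ u = \inf_j (f(y_j) + u_j)$. The bound on the gradient holds for finite minima and passes to weak limits. For (ii), take a line on which all the $u_j$ are locally absolutely continuous, and use that $d(y,y') = \sup_j |d(y,y_j) - d(y',y_j)|$. The metric derivative is identified as in the proof of \cite[Theorem 1.1.2]{AGS}. For (iii), the assumption bounds the difference quotients of each $d(v,y_j)$, whose derivative in the direction $\theta$ is therefore in $L^2$ and bounded by $M(\cdot,\theta)$.
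\end{proof}

\begin{defi}
A mapping $u \in H^1_\loc(\Omega,Y)$ is harmonic if $\Dir(u,K) \leqslant \Dir(v,K)$ for every compact set $K \subset \Omega$ and every $v \in H^1_\loc(\Omega,Y)$ which is equal to $u$ outside $K$.
\end{defi}

We will often use an elementary remark. If $m$ is a seminorm on $\R^p$ and $P$ is an orthogonal projection, then $P\theta$ is the midpoint of $\theta$ and of its reflection $2P\theta - \theta$. Hence by convexity
\begin{equation}
\label{equation_projection}
\E_\theta \left[ m(P\theta)^2 \right] \leqslant \E_\theta \left[ m(\theta)^2 \right].
\end{equation}
A first consequence is that regularity can only get worse when the dimension increases.

\begin{lm}
\label{lemma_cylinder}
If $u$ is harmonic on $\Omega \subset \R^p$, then $\tilde u(\xi,\xi') := u(\xi)$ is harmonic on $\Omega \times \R^k$.
\end{lm}

\begin{proof}
Let $v$ be equal to $\tilde u$ outside $K \times K'$, where $K \subset \Omega$ and $K' \subset \R^k$ are compact. For a.e.\ $\xi'$ the slice $v(\cdot,\xi')$ belongs to $H^1_\loc(\Omega,Y)$ and is equal to $u$ outside $K$. By \eqref{equation_projection} we have $e_v(\xi,\xi') \geqslant \frac{p}{p+k} e_{v(\cdot,\xi')}(\xi)$, with equality when $v = \tilde u$. It remains to integrate over $K$, to use the minimality of $u$, and to integrate over $K'$.
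\end{proof}

\section{Regularity up to dimension six}
\label{section_regularity}

The goal of this section is the following result. Together with Theorem \ref{theorem_barycenter}, the case $q=1$ gives the first half of the theorem stated in the introduction.

\begin{theo}
\label{theorem_regularity}
Assume either that $q=1$ and $p \leqslant 6$, or that $q=2$ and $p \leqslant 5$. There exist $\alpha \in (0,1)$ and $C < +\infty$, depending only on $p$, with the following property. If $Y$ is $q$-barycentric and $u : \Omega \to Y$ is harmonic, then $u$ has a continuous representative, and
\begin{equation*}
d(u(\xi),u(\xi'))^2 \leqslant C \left( \frac{|\xi-\xi'|}{R} \right)^{2\alpha} R^{2-p} \, \Dir(u,B(\xi_0,R))
\end{equation*}
whenever $\overline{B(\xi_0,R)} \subset \Omega$ and $\xi,\xi' \in B(\xi_0,R/4)$.
\end{theo}

\noindent By Lemma \ref{lemma_cylinder}, the cases $p \leqslant 2$ follow from the case $p=3$. In the rest of the section we assume $p \geqslant 3$.

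\subsection{A measure-valued extension of the identity}

Fix $\eta \in C^\infty_c((0,1))$. For $\xi = r\omega \in B \setminus \{0\}$, let $n$ be a random vector uniformly distributed on the unit sphere of $\omega^\perp$. The mean over $n$ is denoted by $\E_n$. We set
\begin{equation*}
z(\xi,n) := \cos \eta(r) \, \omega + \sin \eta(r) \, n \in \Sph,
\end{equation*}
and we call $\pibf(\xi)$ the law of $z(\xi,n)$. In particular $\pibf(\xi) = \delta_\omega$ when $r$ is close to $0$ or to $1$. To a direction $\theta = s\omega + \tau$ we associate the velocity
\begin{equation*}
\vbf(\xi,\theta,n) := \frac{\cos \eta \, \tau - \sin \eta \, (n \cdot \tau) \, \omega}{r} + s \, \eta'(r) \, ( - \sin \eta \, \omega + \cos \eta \, n ),
\end{equation*}
which is tangent to $\Sph$ at $z(\xi,n)$. Splitting $\tau$ along $n$ and orthogonally to $n$, we find
\begin{equation}
\label{equation_speed}
r^2 |\vbf|^2 = \left( n \cdot \tau + s \, r \eta' \right)^2 + \cos^2 \eta \, \left( |\tau|^2 - (n \cdot \tau)^2 \right).
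\end{equation}

The field $\vbf$ transports $\pibf$ in the following sense. Let $\xi_t = \xi + t\theta = r_t \omega_t$ be a segment contained in $B \setminus \{0\}$. Let $R_t$ be the rotation which sends $\omega$ to $\omega_t$ and fixes the vectors orthogonal to both $\xi$ and $\theta$. Writing $\theta = s_t \omega_t + \tau_t$, we have $\dot r_t = s_t$ and $\dot R_t R_t^{-1} = (\tau_t \omega_t^T - \omega_t \tau_t^T)/r_t$. The vector $n_t := R_t n$ is uniform on the unit sphere of $\omega_t^\perp$. Therefore
\begin{equation}
\label{equation_transport}
z_t := z(\xi_t,n_t) \ \text{ has law } \pibf(\xi_t), \qquad \dot z_t = \vbf(\xi_t,\theta,n_t).
\end{equation}
As $\vbf$ is linear in $\theta$, this says that $\pibf$ solves the generalized continuity equation of \cite{Brenier,Lavenant}. The coupling depends on the segment: after a closed loop in $B$, the vector $n$ is in general rotated.

The relevant energy of $\pibf$ is, for $q \in \{1,2\}$,
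\begin{equation*}
I_q(\eta) := \int_0^1 r^{p-1} \, \E_\theta \left[ \left( \E_n |\vbf|^q \right)^{2/q} \right] \ddr r.
\end{equation*}
By rotation invariance the integrand does not depend on $\omega$. For $\eta = 0$, both values of $q$ give
\begin{equation*}
I_0 := \frac{p-1}{p(p-2)}.
\end{equation*}

\begin{prop}
\label{proposition_gain}
If $q=1$ and $3 \leqslant p \leqslant 6$, or if $q=2$ and $3 \leqslant p \leqslant 5$, there exists $\eta \in C^\infty_c((0,1))$ such that $I_q(\eta) < I_0$.
\end{prop}

\begin{proof}
We have $\E_n[n \cdot \tau] = 0$ and $\E_n[(n \cdot \tau)^2] = |\tau|^2/(p-1)$. Thus \eqref{equation_speed} gives
\begin{equation}
\label{equation_I2}
I_2(\eta) = I_0 + \frac{1}{p} \int_0^1 r^{p-3} \left[ (r\eta')^2 - (p-2) \sin^2 \eta \right] \ddr r.
\end{equation}
Moreover
\begin{equation*}
I_1(\eta) = I_2(\eta) - \int_0^1 r^{p-3} \, \E_\theta \left[ \Var_n ( r|\vbf| ) \right] \ddr r.
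\end{equation*}
We take $\eta = \varepsilon \zeta$ and let $\varepsilon \to 0$. If $r$ and $\theta$ are fixed and $\tau \neq 0$, then by \eqref{equation_speed}, uniformly in $n$,
\begin{equation*}
r|\vbf| = |\tau| + \varepsilon \, s \, r\zeta' \, \frac{n \cdot \tau}{|\tau|} + O(\varepsilon^2).
\end{equation*}
So $\varepsilon^{-2} \Var_n(r|\vbf|)$ converges to $s^2 (r\zeta')^2/(p-1)$. By Fatou's lemma,
\begin{equation}
\label{equation_I1}
\limsup_{\varepsilon \to 0} \frac{I_1(\varepsilon \zeta) - I_0}{\varepsilon^2} \leqslant \frac{p-2}{p(p-1)} \int_0^1 r^{p-3} \left[ (r\zeta')^2 - (p-1) \zeta^2 \right] \ddr r.
\end{equation}
Now choose $\zeta(r) = r^{-(p-2)/2} \chi(\ln r)$ with $\chi \in C^\infty_c((-\infty,0))$. For any constant $b$,
\begin{equation*}
\int_0^1 r^{p-3} \left[ (r\zeta')^2 - b \zeta^2 \right] \ddr r = \int_{-\infty}^0 \left[ (\chi')^2 + \left( \frac{(p-2)^2}{4} - b \right) \chi^2 \right].
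\end{equation*}
If $b > (p-2)^2/4$, this is negative once $\chi$ has been sufficiently dilated. The value $b = p-1$ of \eqref{equation_I1} is admissible for $3 \leqslant p \leqslant 6$. The value $b = p-2$, which comes from \eqref{equation_I2}, is admissible for $3 \leqslant p \leqslant 5$.
\end{proof}

\noindent For $q=2$ the proposition shows that $\pibf$ has less energy than $\xi/|\xi|$. In view of \cite{BCL,Lin}, no superposition of ordinary mappings from $B$ to $\Sph$ with the same boundary values could achieve this.

\subsection{Extension of Sobolev mappings}

For $g \in H^1(\Sph,Y)$, let $\mathcal{E}(g)$ be the mean of $m_g(z,w)^2$ over the unit tangent bundle of $\Sph$, that is over the pairs $(z,w)$ of orthogonal unit vectors.

\begin{prop}
\label{proposition_extension}
Let $Y$ be $q$-barycentric, $g \in H^1(\Sph,Y)$ and $\eta \in C^\infty_c((0,1))$. Define
\begin{equation*}
v(\xi) := \beta \left( g \# \pibf(\xi) \right).
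\end{equation*}
Then $v \in H^1(B,Y)$, one has $v(\xi) = g(\xi/|\xi|)$ near $\dr B$, and $\Dir(v,B) \leqslant |\Sph| \, I_q(\eta) \, \mathcal{E}(g)$.
\end{prop}

\begin{proof}
We fix a Borel representative of $g$. For each $r$, if $\omega$ is uniform then so is $z(r\omega,n)$. In particular $g \# \pibf(\xi)$ has a finite second moment for a.e.\ $\xi$, so that $v$ is well defined, and $d(v,y_1) \in L^2(B)$. Near $\dr B$ we have $v = \beta(\delta_{g(\omega)}) = g(\omega)$.

\medskip

\emph{The speed of $v$}. Fix $\theta \in \Sph$ and $h > 0$. Let $K$ be a compact set of points $\xi$ such that $[\xi,\xi+h\theta] \subset B \setminus \{0\}$. With the notations of \eqref{equation_transport}, every smooth function $\varphi$ on $\Sph$ satisfies
\begin{equation*}
|\varphi(z_h) - \varphi(z_0)| \leqslant \int_0^h |\nabla \varphi(z_t) \cdot \dot z_t| \ddr t.
\end{equation*}
The map $(\xi,n) \mapsto (\xi_t,n_t)$ preserves the measure $\ddr \xi \, \ddr n$. Hence, when $\xi$ ranges over $K$, the image of this measure by $z_t$ is bounded by a multiple of $\sigma$. The velocities $\dot z_t$ are bounded as well. Both sides of the inequality are thus continuous from $H^1(\Sph)$ to $L^1(\ddr \xi \, \ddr n)$, and the inequality holds for a.e.\ $(\xi,n)$ if $\varphi \in H^1(\Sph)$. Applying it to the functions $d(g,y_j)$ and taking the supremum over $j$, we get
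\begin{equation*}
d(g(z_h),g(z_0)) \leqslant \int_0^h m_g(z_t,\dot z_t) \ddr t.
\end{equation*}
The pair $(g(z_0),g(z_h))$ is a coupling of $g \# \pibf(\xi)$ and $g \# \pibf(\xi+h\theta)$. Since $\beta$ is $1$-Lipschitz, Minkowski's inequality yields, for a.e.\ $\xi \in K$,
\begin{equation*}
d(v(\xi+h\theta),v(\xi)) \leqslant \int_0^h M(\xi+t\theta,\theta) \ddr t, \qquad M(\xi,\theta) := \left( \E_n \left[ m_g(z,\vbf)^q \right] \right)^{1/q}.
\end{equation*}
The segments which meet the origin form a negligible set. Moreover $|\vbf| \leqslant C/r$ and $p \geqslant 3$, so that $M(\cdot,\theta) \in L^2(B)$ for every $\theta$. By Proposition \ref{proposition_sobolev} (iii), $v \in H^1(B,Y)$ and $m_v \leqslant M$.

\medskip

\emph{Averaging}. Set $a := |\vbf|^2$ if $q=2$, and $a := |\vbf| \, \E_n |\vbf|$ if $q=1$. In both cases $\E_n[a] = (\E_n |\vbf|^q)^{2/q}$, and
\begin{equation*}
M(\xi,\theta)^2 \leqslant \E_n \left[ a \; m_g \left( z, \frac{\vbf}{|\vbf|} \right)^2 \right],
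\end{equation*}
where the integrand is $0$ if $\vbf = 0$. Indeed this is an equality for $q=2$, and it is the Cauchy--Schwarz inequality for $q=1$.

Fix $r$ and let $\omega$ and $\theta$ be independent and uniform. The law of $(\omega,\theta,n)$ and the weight $a$ are invariant under the orthogonal group, while $z$ and $\vbf$ are equivariant. So the image by $(z,\vbf/|\vbf|)$ of this law, weighted by $a$, is an invariant measure on the unit tangent bundle. The group acts transitively on this bundle, hence the image is a multiple of the uniform measure. Consequently
\begin{equation*}
\E_\omega \E_\theta \left[ M(r\omega,\theta)^2 \right] \leqslant \E_\theta \left[ \left( \E_n |\vbf|^q \right)^{2/q} \right] \mathcal{E}(g).
\end{equation*}
We conclude by multiplying by $|\Sph| r^{p-1}$ and integrating over $r$.
\end{proof}

\subsection{Decay of the energy}

\begin{proof}[Proof of Theorem \ref{theorem_regularity}]
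Take $\eta$ given by Proposition \ref{proposition_gain}, and choose $\kappa < 1$ such that $I_q(\eta) \leqslant \kappa I_0$. Up to increasing $\kappa$, we can write $(p-2)/\kappa = p-2+2\alpha$ with $\alpha \in (0,1)$. These numbers do not depend on $Y$.

Consider a closed ball $\overline{B(\xi_1,\rho)} \subset \Omega$ and set $E(r) := \Dir(u,B(\xi_1,r))$, which is absolutely continuous on $[0,\rho]$. We slice the countably many scalar functions $u_j$. For a.e.\ $r \in (0,\rho)$, the mapping $g(z) := u(\xi_1 + rz)$ belongs to $H^1(\Sph,Y)$, the functions $d(g,y_j)$ are the traces of the $u_j$ on the sphere, and $m_g(z,w) = r \, m_u(\xi_1+rz,w)$ for $w \perp z$. By \eqref{equation_projection}, applied to the projection on $z^\perp$,
\begin{equation}
\label{equation_boundary_energy}
E'(r) = |\Sph| \, r^{p-1} \, \E_z \left[ e_u(\xi_1+rz) \right] \geqslant |\Sph| \, r^{p-3} \, \frac{p-1}{p} \, \mathcal{E}(g).
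\end{equation}
Let $v$ be the extension of $g$ given by Proposition \ref{proposition_extension}. In $B(\xi_1,r)$, replace $u$ by $v((\cdot-\xi_1)/r)$. For each $j$ the traces of the distance to $y_j$ agree on both sides of the sphere, so the new mapping belongs to $H^1_\loc(\Omega,Y)$. Using the minimality of $u$ and then \eqref{equation_boundary_energy},
\begin{equation*}
E(r) \leqslant r^{p-2} \, \Dir(v,B) \leqslant \kappa \, r^{p-2} \, |\Sph| \, \frac{p-1}{p(p-2)} \, \mathcal{E}(g) \leqslant \frac{\kappa}{p-2} \, r E'(r).
\end{equation*}
This means that $r^{-(p-2+2\alpha)} E(r)$ is nondecreasing.

Now let $\overline{B(\xi_0,R)} \subset \Omega$. Thanks to \eqref{equation_scalar_gradient}, for $\xi_1 \in B(\xi_0,R/2)$, $r \leqslant R/2$ and all $j$,
\begin{equation*}
\int_{B(\xi_1,r)} |\nabla u_j|^2 \leqslant p \left( \frac{2r}{R} \right)^{p-2+2\alpha} \Dir(u,B(\xi_0,R)).
\end{equation*}
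By Morrey's Dirichlet growth theorem \cite[Theorem 3.5.2]{Morrey}, each $u_j$ satisfies the announced H\"older estimate on $B(\xi_0,R/4)$, outside a negligible set and with a constant independent of $j$. Taking the supremum over $j$ gives the estimate for $u$ outside a negligible set. As $Y$ is complete, $u$ has a continuous representative which satisfies it everywhere.
\end{proof}

\section{Failure of regularity in dimension seven}
\label{section_counterexample}

In this section we prove the second half of the theorem stated in the introduction.

\begin{theo}
\label{theorem_counterexample}
There exists a distance on $\Prob(\Sph^6)$ which makes it a compact Busemann space, and for which the mapping
\begin{equation*}
\mubf_0 : \xi \in \R^7 \mapsto \delta_{\xi/|\xi|}
\end{equation*}
is harmonic. Consequently, for every $p \geqslant 7$ there is a harmonic mapping from $\R^p$ to this space which has no continuous representative.
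\end{theo}

\noindent Here $\Prob(\Sph^6)$ is the set of all probability measures on the sphere, and geodesics will be the affine segments. The function $\mu \mapsto \int z_1 \, \mu(\ddr z)$ is then affine along geodesics, but its composition with $\mubf_0$ is $\xi_1/|\xi|$, which is not subharmonic. So the maximum principle also fails for this target.

Until the end of the section $p=7$. We keep the letter $p$ in the formulas to show where this value is used.

\subsection{A calibration for the distance \texorpdfstring{$W_1$}{W1}}

We first endow $\Prob(\Sph)$ with the distance $W_1$ associated with $d_\Sph$, and we denote by $\Dir_1$ the corresponding energy. As $W_1(\delta_z,\delta_{z'}) = d_\Sph(z,z')$, the mapping $\mubf_0$ belongs to $H^1_\loc$ and $m_{\mubf_0}(\xi,\theta) = |\tau|/r$. For a mapping $\mubf : B \to \Prob(\Sph)$, we measure the distance to $\mubf_0$ by
\begin{equation*}
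\mathcal{R}(\mubf) := \int_B \left( \int_\Sph d_\Sph(\omega,z)^2 \, \mubf(\xi,\ddr z) \right) \frac{\ddr \xi}{r^2}.
\end{equation*}

\begin{prop}
\label{proposition_calibration}
There exists $c > 0$ such that, for every $\mubf \in H^1(B,\Prob(\Sph))$ which is equal to $\mubf_0$ near $\dr B$,
\begin{equation*}
\Dir_1(\mubf,B) \geqslant \Dir_1(\mubf_0,B) + c \, \mathcal{R}(\mubf).
\end{equation*}
\end{prop}

The proof needs one fact about the sphere. Fix $\omega \in \Sph$ and let $z$ be a point at distance $t$ from $\omega$. We call $\bar d(t,\ell)$ the mean of $d_\Sph(z,a)$ when $a$ is uniform among the points at distance $\ell$ from $\omega$. It is a $1$-Lipschitz function of $\ell$, and $\bar d(0,\ell) = \ell$. We set
\begin{equation*}
\Gamma(t,\ell) := \sin^2 \ell \, \left( 1 - \dr_\ell \bar d(t,\ell) \right).
\end{equation*}

\begin{lm}
\label{lemma_sphere}
For each $t \in [0,\pi]$, the quantity $\Gamma(t,\ell)$ is a nondecreasing function of $\sin \ell$. Moreover, for each $\ell_0 \in (0,\pi)$ there exists $c_0 > 0$ such that $\Gamma(t,\ell_0) \geqslant c_0 t^2$ for all $t \in [0,\pi]$.
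\end{lm}

\noindent This lemma has nothing to do with the Dirichlet energy, and it is proved in Appendix \ref{section_appendix}.

\begin{proof}[Proof of Proposition \ref{proposition_calibration}]
\emph{A family of vector fields}. Let $\lambda := 5/2$. For $\ell \in (0,\pi)$ we define $\psi = \psi(\ell) \in (-\pi/2,\pi/2)$ by $\tan \psi = - \lambda^{-1} \cot \ell$. This is an increasing diffeomorphism. With $\rho := \lambda^2 \sin^2 \ell + \cos^2 \ell$, one has
\begin{equation}
\label{equation_psi}
\cos \psi = \frac{\lambda \sin \ell}{\sqrt{\rho}}, \qquad \sin \psi = - \frac{\cos \ell}{\sqrt{\rho}}, \qquad \psi' = \frac{\lambda}{\rho} = \frac{\cos^2 \psi + \lambda^2 \sin^2 \psi}{\lambda}.
\end{equation}
Given $a \in \Sph$ and $\xi = r\omega$ with $\omega \neq \pm a$, we set $\ell = \ell_a(\xi) := d_\Sph(\omega,a)$ and $\ebf := r \nabla \ell_a(\xi)$. Then $\ebf$ is a unit vector orthogonal to $\omega$, and $a = \cos \ell \, \omega - \sin \ell \, \ebf$. We associate to $a$ the direction
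\begin{equation*}
\Theta := \sin \psi \, \omega + \cos \psi \, \ebf.
\end{equation*}
For fixed $\xi$, the map $a \mapsto \Theta$ is a diffeomorphism of $\Sph \setminus \{\pm \omega\}$. In the coordinates $(\ell,\ebf)$ and $(\psi,\ebf)$, the measure $\sigma$ reads respectively $c_p \sin^{p-2} \ell \, \ddr \ell \, \ddr \ebf$ and $c_p \cos^{p-2} \psi \, \ddr \psi \, \ddr \ebf$, where $\ddr \ebf$ is the uniform probability and $c_p$ is a normalizing constant. So the Jacobian is
\begin{equation*}
J := \psi' \, \frac{\cos^{p-2} \psi}{\sin^{p-2} \ell}.
\end{equation*}
Our vector fields are
\begin{equation*}
X_a(\xi) := \frac{J \cos \psi}{r} \, \Theta.
\end{equation*}
By \eqref{equation_psi}, and because $\cos \ell = \omega \cdot a$ and $\sin \ell \, \ebf = \cos \ell \, \omega - a$, the field $r X_a$ is the product of $\sin \ell$ and of a smooth function of $\omega$. Hence $X_a$ is locally Lipschitz on $\R^p \setminus \{0\}$, including on the axis $\R a$, and it satisfies $|X_a| \leqslant C/r$ and $|\nabla X_a| \leqslant C/r^2$.

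\medskip

\emph{Lower bound on the energy}. The map $\mu \mapsto \int d_\Sph(z,a) \mu(\ddr z)$ is $1$-Lipschitz for $W_1$. By Proposition \ref{proposition_sobolev} (i), the function
\begin{equation*}
w_a(\xi) := \int_\Sph d_\Sph(z,a) \, \mubf(\xi,\ddr z)
\end{equation*}
belongs to $H^1(B)$, and $m_{\mubf}(\xi,\Theta) \geqslant |\nabla w_a(\xi) \cdot \Theta|$ for a.e.\ $(\xi,a)$. On the other hand $m_{\mubf_0}(\xi,\Theta) = \nabla \ell_a(\xi) \cdot \Theta = \cos \psi / r$. By convexity of the square,
\begin{equation*}
m_{\mubf}(\xi,\Theta)^2 - m_{\mubf_0}(\xi,\Theta)^2 \geqslant 2 \, \frac{\cos \psi}{r} \, \Theta \cdot \nabla (w_a - \ell_a).
\end{equation*}
We multiply by $J$ and we integrate, first over $a$ and then over $\xi$. The function $w_a - \ell_a$ is bounded and vanishes near $\dr B$. We can integrate by parts, and the origin does not contribute because $p \geqslant 3$. This gives
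\begin{equation}
\label{equation_lower_bound}
\Dir_1(\mubf,B) - \Dir_1(\mubf_0,B) \geqslant - 2 \int_B \int_\Sph (\nabla \cdot X_a) \, (w_a - \ell_a) \, \sigma(\ddr a) \ddr \xi.
\end{equation}

\medskip

\emph{The divergence}. In spherical coordinates, the field $r^{-1}(f(\ell)\omega + g(\ell)\ebf)$ has divergence $r^{-2} [ (p-2) f + \sin^{2-p} \ell \, (\sin^{p-2} \ell \; g)' ]$. Therefore
\begin{equation*}
r^2 \sin^{p-2} \ell \; \nabla \cdot X_a = (p-2) \sin \psi \cos^{p-1} \psi \; \psi' + \left( \cos^p \psi \; \psi' \right)' = - N'(\ell),
\end{equation*}
where
\begin{equation*}
N(\ell) := \cos^p \psi \left( \frac{p-2}{p} - \psi' \right).
\end{equation*}
We insert this formula and the definition of $w_a$ in \eqref{equation_lower_bound}, and we obtain
\begin{equation}
\label{equation_G}
\Dir_1(\mubf,B) - \Dir_1(\mubf_0,B) \geqslant 2 \int_B \left( \int_\Sph G(d_\Sph(\omega,z)) \, \mubf(\xi,\ddr z) \right) \frac{\ddr \xi}{r^2},
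\end{equation}
with
\begin{equation*}
G(t) := c_p \int_0^\pi N'(\ell) \left( \bar d(t,\ell) - \ell \right) \ddr \ell = c_p \int_0^\pi \frac{N(\ell)}{\sin^2 \ell} \, \Gamma(t,\ell) \, \ddr \ell.
\end{equation*}
The last equality is an integration by parts, as $N$ vanishes at $0$ and at $\pi$.

\medskip

\emph{The sign of $G$}. By \eqref{equation_psi}, $\psi'$ decreases from $5/2$ to $2/5$ when $\sin \ell$ increases from $0$ to $1$. Since $(p-2)/p = 5/7$, there exists $\ell_0 \in (0,\pi/2)$ such that $N(\ell)$ has the sign of $\sin \ell - \sin \ell_0$. By Lemma \ref{lemma_sphere}, it follows that $N(\ell) (\Gamma(t,\ell) - \Gamma(t,\ell_0)) \geqslant 0$ for all $\ell$. Hence
\begin{equation*}
G(t) \geqslant \Gamma(t,\ell_0) \; c_p \int_0^\pi \frac{N(\ell)}{\sin^2 \ell} \ddr \ell.
\end{equation*}
To compute this integral we use $\ddr \ell / \sin^2 \ell = \lambda \, \ddr \psi / \cos^2 \psi$, and the fact that $\sin^2 \psi$ has mean $1/p$ for the probability $c_p \cos^{p-2} \psi \, \ddr \psi$:
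\begin{align*}
c_p \int_0^\pi \frac{N(\ell)}{\sin^2 \ell} \ddr \ell
& = c_p \int_{-\pi/2}^{\pi/2} \left( \lambda \frac{p-2}{p} - \cos^2 \psi - \lambda^2 \sin^2 \psi \right) \cos^{p-2} \psi \, \ddr \psi \\
& = \frac{(p-2) \lambda - (p-1) - \lambda^2}{p} = \frac{1}{28}.
\end{align*}
Thus $G(t) \geqslant c_0 t^2/28$ by Lemma \ref{lemma_sphere}, and \eqref{equation_G} concludes the proof.
\end{proof}

\noindent The polynomial $(p-2)\lambda - (p-1) - \lambda^2$ takes positive values exactly when $(p-2)^2/4 > p-1$. In other words, the calibration starts to work as soon as the competitor of Section \ref{section_regularity} stops working.

\subsection{Counterexample}

The space $(\Prob(\Sph),W_1)$ is $1$-barycentric, but it is not a Busemann space because its geodesics are not unique. We correct this by adding a small Hilbertian term.

\begin{proof}[Proof of Theorem \ref{theorem_counterexample}]
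\emph{The target}. Let $\Phi(z) := (z^{\otimes k}/\sqrt{k!})_{k \geqslant 0}$. This is a smooth map from $\Sph$ to a Hilbert space, and $\langle \Phi(z),\Phi(z') \rangle = e^{z \cdot z'}$. For a signed measure $\mu$ we set $\Phi(\mu) := \int \Phi \, \ddr \mu$. The map $\mu \mapsto \Phi(\mu)$ is injective, as a measure on $\Sph$ is determined by its moments. Given $\varepsilon > 0$, we define
\begin{equation*}
d_\varepsilon(\mu,\nu)^2 := W_1(\mu,\nu)^2 + \varepsilon \, |\Phi(\mu) - \Phi(\nu)|^2.
\end{equation*}
Recall that $W_1(\mu,\nu)$ is a norm of $\mu - \nu$. So $d_\varepsilon$ comes from a norm on the signed measures of total mass zero, and this norm is strictly convex thanks to the Hilbertian term. Hence $(\Prob(\Sph),d_\varepsilon)$ is a Busemann space. Since $\Phi$ is Lipschitz, $d_\varepsilon$ is bilipschitz equivalent to $W_1$. In particular the space is compact, and the two distances define the same Sobolev mappings. By Proposition \ref{proposition_sobolev} (ii), the energy associated with $d_\varepsilon$ is
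\begin{equation*}
\Dir(\mubf,B) = \Dir_1(\mubf,B) + \frac{\varepsilon}{p} \int_B |\nabla (\Phi \circ \mubf)|^2.
\end{equation*}

\medskip

\emph{Minimality}. Let $\mubf \in H^1(B,\Prob(\Sph))$ be equal to $\mubf_0$ near $\dr B$. Set $f := \Phi \circ \mubf$ and $f_0 := \Phi \circ \mubf_0$. By convexity and an integration by parts,
\begin{equation*}
\int_B |\nabla f|^2 - \int_B |\nabla f_0|^2 \geqslant - 2 \int_B \langle \Delta f_0, f - f_0 \rangle.
\end{equation*}
If $t = d_\Sph(\omega,z)$, then
\begin{equation*}
\langle \Delta f_0(\xi), \Phi(z) \rangle = \Delta_\xi \, e^{\omega \cdot z} = \frac{k(t)}{r^2}, \qquad k(t) := \left( \sin^2 t - (p-1) \cos t \right) e^{\cos t}.
\end{equation*}
The function $k$ is smooth and even, so $|k(t) - k(0)| \leqslant C t^2$. It follows that $\int_B \langle \Delta f_0, f - f_0 \rangle \leqslant C \mathcal{R}(\mubf)$. Together with Proposition \ref{proposition_calibration}, this gives
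\begin{equation*}
\Dir(\mubf,B) - \Dir(\mubf_0,B) \geqslant \left( c - \frac{2 C \varepsilon}{p} \right) \mathcal{R}(\mubf).
\end{equation*}
We fix $\varepsilon$ so small that the constant is positive. Then $\mubf_0$ is the unique minimizer in $B$. It is invariant under dilations, so the same holds in every ball centered at the origin, and $\mubf_0$ is harmonic on $\R^7$.

\medskip

\emph{Discontinuity}. The essential range of $\mubf_0$ on any neighborhood of the origin is the set of all Dirac masses, so $\mubf_0$ has no continuous representative. For $p > 7$ we apply Lemma \ref{lemma_cylinder}.
\end{proof}

\section{Examples}
\label{section_examples}

We end with two specific targets. For the first one, regularity fails although the target is linear and finite-dimensional. For the second one, it holds although the target is positively curved.

\subsection{A finite-dimensional normed space}

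Let $Y$ be the space of symmetric $13 \times 13$ matrices with zero trace, which has dimension $90$. We write $\langle A,A' \rangle := \mathrm{Tr}(AA')$, and we denote by $\|A\|_1$ the sum of the absolute values of the eigenvalues of $A$. We endow $Y$ with the strictly convex norm
\begin{equation*}
\|A\|^2 := \|A\|_1^2 + \varepsilon \langle A,A \rangle, \qquad \varepsilon := \frac{1}{20}.
\end{equation*}

\begin{theo}
\label{theorem_normed}
The mapping $u_0(\xi) := \omega \omega^T - \frac{1}{13} \Id$ is harmonic from $\R^{13}$ to $Y$. Consequently, for every $p \geqslant 13$ there is a harmonic mapping from $\R^p$ to $Y$ which has no continuous representative.
\end{theo}

\begin{proof}
Let $p=13$. We have $\dr_\theta u_0 = (\omega \tau^T + \tau \omega^T)/r$, so that $\|\dr_\theta u_0\|_1 = 2|\tau|/r$. For $\tau \neq 0$, set $\hat\tau := \tau/|\tau|$ and let $\Pi$ be the orthogonal projection on $\{\omega,\tau\}^\perp$. Given $\gamma \in [-1,1]$, the matrix
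\begin{equation*}
F := \omega \hat\tau^T + \hat\tau \omega^T + \gamma \sgn(s) \, \Pi
\end{equation*}
has operator norm $1$ and satisfies $\langle F, \dr_\theta u_0 \rangle = \|\dr_\theta u_0\|_1$. Therefore, for every $A \in Y$,
\begin{equation*}
\|\dr_\theta u_0 + A\|^2 - \|\dr_\theta u_0\|^2 \geqslant 2 \left\langle (2+\varepsilon) \, \dr_\theta u_0 + \frac{2 \gamma |\tau| \sgn(s)}{r} \, \Pi, \, A \right\rangle.
\end{equation*}
Let $\varphi \in H^1(\R^p,Y)$ be supported in a compact set $K$, take $A = \dr_\theta \varphi$, and average over $\theta$. In the term which contains $\Pi$, only the radial part $s \, \dr_r \varphi$ of $\dr_\theta \varphi$ contributes. The mean of $\Pi$ over $\hat\tau$ is $\frac{p-2}{p-1}(\Id - \omega\omega^T)$, and $\varphi$ has zero trace. With $b := \E_\theta[|s| |\tau|]$, we get
\begin{equation*}
e_{u_0+\varphi} - e_{u_0} \geqslant \frac{2(2+\varepsilon)}{p} \langle \nabla u_0, \nabla \varphi \rangle - 4 \gamma b \, \frac{p-2}{p-1} \, \frac{\langle u_0, \dr_r \varphi \rangle}{r}.
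\end{equation*}
The entries of $u_0$ are spherical harmonics of degree $2$, hence $\Delta u_0 = -2p \, u_0/r^2$. Integrating by parts both terms,
\begin{equation*}
\Dir(u_0+\varphi,K) - \Dir(u_0,K) \geqslant 4 \left( 2 + \varepsilon + \gamma b \, \frac{(p-2)^2}{p-1} \right) \int_{\R^p} \frac{\langle u_0,\varphi \rangle}{r^2} \ddr \xi.
\end{equation*}
For $p=13$, the variable $s$ has density $\frac{693}{512}(1-s^2)^5$ on $[-1,1]$. Thus $b = \frac{693}{512} \cdot \frac{2}{13}$, and
\begin{equation*}
b \, \frac{(p-2)^2}{p-1} = \frac{83853}{39936} > 2.09 > 2 + \varepsilon.
\end{equation*}
So we can choose $\gamma \in [-1,0]$ for which the right hand side vanishes, and $u_0$ is harmonic. It is $0$-homogeneous and not constant, hence discontinuous at the origin. Higher dimensions follow from Lemma \ref{lemma_cylinder}.
\end{proof}

\subsection{The quadratic Wasserstein space}

Let $X$ be a complete separable metric space and $Y := (\Prob_2(X),W_2)$. This space is $2$-barycentric. Indeed, for $\Lambda \in \Prob_2(Y)$ let $\beta(\Lambda) := \int \mu \, \Lambda(\ddr \mu)$ be the mixture of the measures $\mu$. Since $W_2^2$ is jointly convex, every coupling of $\Lambda$ and $\Lambda'$ satisfies $W_2^2(\beta(\Lambda),\beta(\Lambda')) \leqslant \int W_2^2(\mu,\mu')$. The case $q=2$ of Theorem \ref{theorem_regularity} then reads as follows.

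\begin{crl}
\label{corollary_wasserstein}
If $p \leqslant 5$, every harmonic mapping from an open subset of $\R^p$ to $(\Prob_2(X),W_2)$ is locally H\"older continuous, with an exponent which does not depend on $X$.
\end{crl}

\noindent When $X$ is a compact convex subset of a Euclidean space, the energy of \cite{Lavenant} is a multiple of ours, and its boundary values are not affected by a change in a compact subset of the interior \cite[Sections 3.3--3.5]{Lavenant}. The corollary therefore applies to every solution of the Dirichlet problem considered there. We do not know whether these solutions are continuous for $p \geqslant 6$.

\appendix

\section{Mean distances on the sphere}
\label{section_appendix}

We prove Lemma \ref{lemma_sphere} with the help of Crofton's formula. Recall that $\Sph$ is the unit sphere of $\R^7$.

\begin{proof}[Proof of Lemma \ref{lemma_sphere}]
Let $\zeta$ be uniform on $\Sph$. The hyperplane $\zeta^\perp$ separates two points $z$ and $a$ with probability $d_\Sph(z,a)/\pi$, so that
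\begin{equation*}
d_\Sph(z,a) = \frac{\pi}{2} \left( 1 - \E_\zeta \left[ \sgn(\zeta \cdot z) \sgn(\zeta \cdot a) \right] \right).
\end{equation*}
We write $\zeta$ as a positive multiple of $U\omega + \zeta'$, where $\zeta'$ is a unit vector of $\omega^\perp$. The real random variable $U$ is integrable and has a positive continuous density.

If $n$ is uniform on the unit sphere of $\omega^\perp$, then $n \cdot \zeta'$ has a density proportional to $(1-x^2)_+^{3/2}$. Hence the function $F(x) := \E_n[\sgn(x + n \cdot \zeta')]$ is odd, nondecreasing and of class $C^1$. Its derivative $F'$ is even, nonincreasing on $[0,+\infty)$ and positive on $(-1,1)$.

By symmetry, $\bar d(t,\ell)$ is also the mean of $d_\Sph(z,a)$ when $z$ and $a$ are independent and uniform among the points at distances $t$ and $\ell$ from $\omega$. Conditioning on $\zeta$, we find
\begin{equation*}
\bar d(t,\ell) = \frac{\pi}{2} \left( 1 - \E \left[ F(U \cot t) F(U \cot \ell) \right] \right),
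\end{equation*}
with the conventions $\cot 0 = +\infty$, $\cot \pi = -\infty$ and $F(\pm\infty) = \pm 1$. We differentiate with respect to $\ell$:
\begin{equation*}
\sin^2 \ell \; \dr_\ell \bar d(t,\ell) = \frac{\pi}{2} \, \E \left[ |U| \, F(|U| \cot t) \, F'(U \cot \ell) \right].
\end{equation*}
For $t=0$ the left hand side is $\sin^2 \ell$. Subtracting the two identities gives
\begin{equation*}
\Gamma(t,\ell) = \frac{\pi}{2} \, \E \left[ |U| \left( 1 - F(|U| \cot t) \right) F'(U \cot \ell) \right].
\end{equation*}
The first two factors are nonnegative and do not depend on $\ell$. The third one is a nonincreasing function of $|\cot \ell|$, that is a nondecreasing function of $\sin \ell$. This proves the first assertion.

For the second one, choose $\delta \in (0,1/2]$ such that $\delta \pi |\cot \ell_0| \leqslant 1/2$, and keep only the event $|U| \leqslant \delta t$. On this event $|U| \cot t \leqslant 1/2$, because $t \cot t \leqslant 1$, and $|U \cot \ell_0| \leqslant 1/2$. Therefore
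\begin{equation*}
\Gamma(t,\ell_0) \geqslant \frac{\pi}{2} \left( 1 - F(1/2) \right) F'(1/2) \; \E \left[ |U| \mathbf{1}_{|U| \leqslant \delta t} \right] \geqslant c_0 t^2. \qedhere
\end{equation*}
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{Basso} G. Basso, Extending and improving conical bicombings, \emph{Enseign. Math.} 70 (2024).

\bibitem{Brenier} Y. Brenier, Extended Monge--Kantorovich theory, in \emph{Optimal transportation and applications}, Lecture Notes in Math. 1813, Springer, 2003.

\bibitem{BCL} H. Brezis, J.-M. Coron and E. H. Lieb, Harmonic maps with defects, \emph{Comm. Math. Phys.} 107 (1986).

\bibitem{Busemann} H. Busemann, Spaces with non-positive curvature, \emph{Acta Math.} 80 (1948).

\bibitem{DLS} C. De Lellis and E. Spadaro, $Q$-valued functions revisited, \emph{Mem. Amer. Math. Soc.} 211 (2011).

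\bibitem{EH} A. Es-Sahib and H. Heinich, Barycentre canonique pour un espace m\'etrique \`a courbure n\'egative, in \emph{S\'eminaire de Probabilit\'es XXXIII}, Lecture Notes in Math. 1709, Springer, 1999.

\bibitem{Gigli} N. Gigli, On the regularity of harmonic maps from $\mathrm{RCD}(K,N)$ to $\mathrm{CAT}(0)$ spaces and related results, \emph{Ars Inven. Anal.} (2023).

\bibitem{GS} M. Gromov and R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} 76 (1992).

\bibitem{GW} C.-Y. Guo and S. Wenger, Area minimizing discs in locally non-compact metric spaces, \emph{Comm. Anal. Geom.} 28 (2020).

\bibitem{JK} W. J\"ager and H. Kaul, Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems, \emph{J. Reine Angew. Math.} 343 (1983).

\bibitem{Jost} J. Jost, \emph{Nonpositive curvature: geometric and analytic aspects}, Birkh\"auser, 1997.

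\bibitem{KS} N. J. Korevaar and R. M. Schoen, Sobolev spaces and harmonic maps for metric space targets, \emph{Comm. Anal. Geom.} 1 (1993).

\bibitem{Lavenant} H. Lavenant, Harmonic mappings valued in the Wasserstein space, \emph{J. Funct. Anal.} 277 (2019), arXiv:1712.07528.

\bibitem{LMTV} H. Lavenant, L. Monsaingeon, L. Tamanini and D. Vorotnikov, Convex functions defined on metric spaces are pulled back to subharmonic ones by harmonic maps, arXiv:2107.09589.

\bibitem{LN} J. R. Lee and A. Naor, Extending Lipschitz functions via random metric partitions, \emph{Invent. Math.} 160 (2005).

\bibitem{Lin} F.-H. Lin, A remark on the map $x/|x|$, \emph{C. R. Acad. Sci. Paris S\'er. I} 305 (1987).

\bibitem{LW} A. Lytchak and S. Wenger, Regularity of harmonic discs in spaces with quadratic isoperimetric inequalities, \emph{Calc. Var. Partial Differential Equations} 55 (2016).

\bibitem{MN} M. Mendel and A. Naor, Spectral calculus and Lipschitz extension for barycentric metric spaces, \emph{Anal. Geom. Metr. Spaces} 1 (2013).

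\bibitem{MS} A. Mondino and D. Semola, Lipschitz continuity and Bochner--Eells--Sampson inequality for harmonic maps from $\mathrm{RCD}(K,N)$ to $\mathrm{CAT}(0)$ spaces, preprint, 2022.

\bibitem{Morrey} C. B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.

\bibitem{Navas} A. Navas, An $L^1$ ergodic theorem with values in a non-positively curved space via a canonical barycenter map, \emph{Ergodic Theory Dynam. Systems} 33 (2013).

\bibitem{Necas} J. Ne\v{c}as, Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity, in \emph{Theory of nonlinear operators}, Akademie-Verlag, 1977.

\bibitem{Reifenberg} E. R. Reifenberg, An epiperimetric inequality related to the analyticity of minimal surfaces, \emph{Ann. of Math.} 80 (1964).

\bibitem{Reshetnyak1} Yu. G. Reshetnyak, Sobolev-type classes of functions with values in a metric space, \emph{Siberian Math. J.} 38 (1997).

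\bibitem{Reshetnyak2} Yu. G. Reshetnyak, Sobolev-type classes of functions with values in a metric space. II, \emph{Siberian Math. J.} 45 (2004).

\bibitem{SU} R. Schoen and K. Uhlenbeck, Regularity of minimizing harmonic maps into the sphere, \emph{Invent. Math.} 78 (1984).

\bibitem{SY} V. \v{S}ver\'ak and X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, \emph{Proc. Natl. Acad. Sci. USA} 99 (2002).

\bibitem{Tachikawa} A. Tachikawa, A partial regularity result for harmonic maps into Finsler manifolds, \emph{Calc. Var. Partial Differential Equations} 16 (2003).

\bibitem{ZZ} H.-C. Zhang and X.-P. Zhu, Lipschitz continuity of harmonic maps between Alexandrov spaces, \emph{Invent. Math.} 211 (2018).

\end{thebibliography}

\end{document}
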